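\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\rh}{h^{\mathrm{Rok}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sG}{\sigma_G}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\rng}{\mathrm{rng}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Free}{\mathrm{Free}}

\begin{document}

\title[Borel actions and finite generators]{Borel actions of countable groups and finite generating partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Borel generator, Krieger's finite generator theorem, Rokhlin entropy, compressible action, countable groups}

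\begin{abstract}
We prove that a Borel action of a countable group has a finite Borel generator if and only if each of its invariant probability measures has a generating partition of finite Shannon entropy. If the orbits are infinite and every ergodic measure has Rokhlin entropy less than $\log k$, then $k$ pieces suffice. The action need not be free, and no points are discarded.
\end{abstract}
\maketitle

\section{Introduction}

Consider a Borel action of a countable group $G$ on a standard Borel space $X$. A countable Borel partition is a \emph{Borel generator} if its translates generate the Borel $\sigma$-algebra, or equivalently separate points. A Borel generator with at most $k$ pieces is a \emph{$k$-generator}; it amounts to an equivariant Borel embedding of $X$ into the shift $k^G$. A partition is \emph{generating for} an invariant probability measure $\mu$ if its translates generate the Borel sets modulo $\mu$. We write $\E(X)$ for the space of ergodic invariant probability measures. The \emph{Rokhlin entropy} $\rh(\mu)$ of $\mu \in \E(X)$ is the infimum of the Shannon entropies
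$$\sH_\mu(\alpha) = -\sum_{A \in \alpha} \mu(A) \log \mu(A)$$
of the countable partitions which are generating for $\mu$. For an invariant $\sigma$-algebra $\cZ$, the relative entropy $\rh(\mu \mid \cZ)$ is the infimum of $\sH_\mu(\alpha \mid \cZ)$ over those $\alpha$ whose translates, together with $\cZ$, generate the Borel sets modulo $\mu$. The action is \emph{aperiodic} if all orbits are infinite, and \emph{compressible} if it has no invariant probability measure.

Krieger \cite{Kr} showed that an aperiodic ergodic transformation of entropy below $\log k$ has a generating partition with $k$ pieces. For arbitrary countable groups, Seward \cite{S0} proved that an ergodic measure of finite Rokhlin entropy has a finite generating partition. He later obtained the sharp form \cite{S1}: if $\mu$ is ergodic and non-atomic and $\rh(\mu \mid \cZ) < \sH(p)$, then some partition with distribution $p$ generates together with $\cZ$. Alpeev and Seward \cite{AS} extended this to almost every ergodic component of one given measure. Each of these theorems discards a set of measure zero for the given measure. That set may carry many other invariant measures.

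For Borel actions of $\Z$ nothing needs to be discarded. Hochman first treated all invariant measures simultaneously \cite{H13}, and then proved that compressible $\Z$-actions have $2$-generators \cite{H19}. This answered a question of Weiss \cite{W} and gave a Borel Krieger theorem for $\Z$. For free actions of $\Z^d$, there are embedding theorems off a set which is null for all invariant measures \cite{CM}, and on the entire free part of a subshift \cite{CU}. Jackson, Kechris and Louveau \cite{JKL} posed Weiss's question for all countable groups, and Tserunyan \cite{Ts} found $32$-generators for compressible actions having a $\sigma$-compact realization. Hochman and Seward have announced that all compressible actions have $2$-generators (see \cite{CU, FKSV}); we know of no published proof.

We prove Borel generator theorems for all countable groups, whether or not invariant measures are present. The first shows that Shannon entropy is the only obstruction to a finite Borel generator.

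\begin{thm} \label{thm:finite}
A Borel action of a countable group on a standard Borel space has a finite Borel generator if and only if every invariant Borel probability measure has a generating partition of finite Shannon entropy.
\end{thm}

Restricting to one ergodic component recovers the main theorem of \cite{S0}. We deduce Theorem \ref{thm:finite} from our main result, which controls both the size and the distribution of the generator.

\begin{thm} \label{thm:main}
Let $G \acts X$ be an aperiodic Borel action of a countable group, let $\cZ$ be a countably generated invariant $\sigma$-algebra of Borel sets, and let $\Lambda$ be a countable set with at least two elements. Let $\mu \mapsto p^\mu$ be a Borel map from $\E(X)$ to the probability vectors on $\Lambda$ such that
$$\rh(\mu \mid \cZ) < \sH(p^\mu) \quad \text{for every } \mu \in \E(X).$$
Then there is a Borel partition $\{A_i : i \in \Lambda\}$ of $X$ whose translates, together with $\cZ$, generate the Borel $\sigma$-algebra, and which satisfies $\mu(A_i) = p^\mu_i$ for every $\mu \in \E(X)$ and $i \in \Lambda$.

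In particular, if $k \geq 2$ and $\rh(\mu) < \log k$ for every $\mu \in \E(X)$, then $X$ has a $k$-generator.
\end{thm}

No uniform entropy gap is assumed. The theorem contains \cite[Theorem 1.1]{S1}, \cite[Theorem 1.2]{AS} and \cite[Theorem 1.1]{H19}. Its special case $\E(X) = \varnothing$ is the statement announced by Hochman and Seward. We need that case and prove it in full, but claim no priority for it. Even granting that case, Theorem \ref{thm:main} requires a construction which works for every ergodic measure at once, and this is not supplied by \cite{AS}.

The strict entropy inequality can be characterized exactly. Below, $\sqcup$ denotes disjoint union and $\cong$ denotes equivariant Borel isomorphism.

\begin{thm} \label{thm:sharp}
For an aperiodic Borel action $G \acts X$ and $k \geq 2$, the following are equivalent:
\begin{enumerate}
\item[\rm (i)] $\rh(\mu) < \log k$ for every $\mu \in \E(X)$;
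\item[\rm (ii)] $X \sqcup k^G \cong k^G$;
\item[\rm (iii)] $X \sqcup X$ has a $k$-generator.
\end{enumerate}
\end{thm}

For free actions this determines the least size of a Borel generator. When $G = \Z$, the sufficiency below is \cite[Corollary 1.2]{H19}. Let $u_k^G$ be the uniform Bernoulli measure on $k^G$.

\begin{cor} \label{cor:free}
Let $k \geq 2$. A free Borel action of a countably infinite group has a $k$-generator if and only if all of its ergodic measures have Rokhlin entropy less than $\log k$, with at most one exception, which is isomorphic to $u_k^G$.
\end{cor}

We also classify the free parts of the finite full shifts.

\begin{cor} \label{cor:shifts}
Let $G$ be countably infinite and $2 \leq k < n$. Then $\Free(k^G) \cong \Free(n^G)$ if and only if $\rh(u_k^G) < \log k$.
\end{cor}

Several ideas in the proofs are borrowed. Moving words of variable length along orbits by greedy matchings is the method of \cite{S0}, which builds on \cite{Kr}. Expressible maps, blocks cut out of orbits, and partial labelings which remain readable under every extension come from \cite{S1}. In the compressible case we use Tserunyan's reduction to a compression described by boundedly many sets \cite{Ts}. We combine it with Hochman's ideas of exploiting a failure of countable additivity and of inducing on a subset; he suggested in \cite{H19} that the former might be useful for general groups.

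\subsection*{Organization}
Theorems \ref{thm:main} and \ref{thm:finite} are proved, in that order, in Section \ref{sec:construct}. Section \ref{sec:sharp} contains the proofs of Theorem \ref{thm:sharp} and the two corollaries.

\section{Construction of Borel generators} \label{sec:construct}

All actions, sets and maps are Borel. A set is \emph{null} if it has measure zero for every invariant probability measure. Every null set lies in an invariant null set, and the action on an invariant null set is compressible. We write $\sG(\cdots)$ for the smallest invariant $\sigma$-algebra making the listed sets and maps measurable; null sets are not added. A \emph{labeling} is a map $c$ into a countable set $\Lambda$, and we identify it with a partition. Its \emph{itinerary map} $\pi_c : X \to \Lambda^G$, given by $\pi_c(x)(g) = c(g^{-1} x)$, is equivariant and generates $\sG(c)$. We identify a set with its indicator function.

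We use the following published results.
\begin{enumerate}
\item[(F1)] \cite{Fa, Va} Every invariant probability measure is an integral of ergodic ones. If $\E(X) \neq \varnothing$, then $\E(X)$ is standard Borel and there is an invariant map $e : X \to \E(X)$ with $\mu(e^{-1}(\mu)) = 1$ for all $\mu \in \E(X)$.
\item[(F2)] \cite{Na}, \cite[Chapter 4]{BK}, \cite[Section 2]{DJK} If $X$ is compressible, there are injections $\theta_n : X \to X$, $n \in \N$, with disjoint ranges and with $\theta_n(x) \in G x$.
\item[(F3)] \cite[Section 3]{DJK} If $Q$ meets every orbit, then a finite measure on $Q$ which is invariant for the orbit relation restricted to $Q$ extends to an invariant $\sigma$-finite measure on $X$.
\item[(F4)] \cite[Section 4]{KST} A Borel graph of degree at most $d < \infty$ has a Borel maximal independent set and a Borel proper $(d+1)$-coloring.
\item[(F5)] \cite[Proposition 7.4]{KM} For each $n \geq 1$, a countable Borel equivalence relation with infinite classes has a Borel subrelation all of whose classes have size $n$.
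\item[(F6)] \cite[Theorem 8.7]{Ts} If $X$ is aperiodic, there is $B \subseteq X$ such that $\pi_B(x)$ has infinite orbit for every $x$.
\end{enumerate}

Let $\cF$ be an invariant $\sigma$-algebra. As in \cite{S1}, an injection $\theta : A \to X$ is \emph{$\cF$-expressible} if $A \in \cF$ and $\theta(x) = g(x) x$ for an $\cF$-measurable $g : A \to G$. We omit $\cF$ when it is the Borel $\sigma$-algebra. Such maps preserve invariant measures and are closed under inverses and composition. For every invariant $\Sigma \supseteq \cF$, they take sets in $\Sigma$ to sets in $\Sigma$. If $\pi : X \to Y$ is equivariant and $\theta(y) = g(y) y$ is expressible on $Y$, then its \emph{lift} $x \mapsto g(\pi(x)) x$ is a $\sG(\pi)$-expressible bijection from $\pi^{-1}(\dom\, \theta)$ to $\pi^{-1}(\rng\, \theta)$.

The first lemma is the matching construction of \cite{S0}.

\begin{lem}[Seward] \label{lem:match}
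For $A, B \subseteq X$ there is a $\sG(A, B)$-expressible map $\theta$ from a subset of $A$ into $B$ such that no orbit meets both $A \setminus \dom\, \theta$ and $B \setminus \rng\, \theta$. If $\mu \in \E(X)$ and $\mu(A) \leq \mu(B)$, then $\mu(A \setminus \dom\, \theta) = 0$.
\end{lem}

\begin{proof}
List $G$ as $g_0, g_1, \ldots$. At stage $n$, match each unmatched $x \in A$ with $g_n x$ if the latter is an unmatched point of $B$. This gives the first assertion. If $\mu(A \setminus \dom\, \theta) > 0$, then ergodicity gives $\mu(B) = \mu(\rng\, \theta) = \mu(\dom\, \theta) < \mu(A)$.
\end{proof}

Suppose that $R$ meets every orbit of an action $G \acts Y$ in an infinite set. Halving repeatedly by (F5), we get disjoint sets $R_0, R_1, \ldots \subseteq R$, each meeting every orbit in an infinite set, with $\nu(R_j) = 2^{-j-1} \nu(R)$ for all invariant $\nu$. We call these a \emph{dyadic sequence} in $R$. They allow us to record invariant information; a similar statement appears in \cite{Ts}.

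\begin{lem} \label{lem:inv}
Let $R \subseteq Y$ be as above, let $\pi : X \to Y$ be equivariant, and let $f$ be an invariant map from $X$ to a standard Borel space. Then $f$ is $\sG(\pi, A)$-measurable for some $A \subseteq \pi^{-1}(R)$.
\end{lem}

\begin{proof}
Take invariant sets $I_j$ generating the $\sigma$-algebra of $f$, and put $A = \bigcup_j (I_j \cap \pi^{-1}(R_j))$. Then $I_j = G(A \cap \pi^{-1}(R_j))$.
\end{proof}

Next we build markers which use only two labels and tolerate stabilizers. A \emph{frame} is a tuple $(F, K_0, \ldots, K_{16})$ of finite subsets of $G$ with
$$1 \in F = F^{-1}, \qquad F^2 \subseteq K_0 \subseteq K_1 \subseteq \cdots \subseteq K_{16}.$$
Given a frame, we put $K = F K_{16} \cup (F K_{16})^{-1}$. A point $x$ \emph{fits} the frame if $F x \neq \{x\}$ and $K_i x \not\subseteq F K_{i-1} x$ for $1 \leq i \leq 16$. A \emph{marker set} is a set $M$ of fitting points such that the sets $K m$, $m \in M$, are pairwise disjoint. By (F4) there is a maximal marker set $M$, and then $K^2 M$ contains every fitting point.

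\begin{lem} \label{lem:marker}
Let $M$ be a marker set, let $D$ meet $F x$ for every $x \in X$, and put $\Delta = D \cup K^2 M$. For any $A_1, \ldots, A_4 \subseteq M$ there is $c_0 : \Delta \to \{0, 1\}$ such that $M, A_1, \ldots, A_4 \in \sG(c)$ for every labeling $c$ of $X$ extending $c_0$.
\end{lem}

\begin{proof}
Encode the four sets by $t : M \to \{1, \ldots, 16\}$. For $m \in M$ choose, in a Borel way, a point $v(m) \in K_{t(m)} m \setminus F K_{t(m)-1} m$. Put $S = \bigcup_{m \in M} F v(m)$. Then $S \subseteq K M$ and $S \cap K m = F v(m)$. The set $F v(m)$ meets $K_{t(m)} m$ and misses $K_{t(m)-1} m$. Hence
\begin{equation} \label{eq:marker}
t(m) = \min \{ i : K_i m \cap S \neq \varnothing \}, \qquad F^2 m \cap (M \cup S) = \{m\}.
\end{equation}
Let $c_0$ be $1$ on $M \cup S$ and $0$ on the rest of $\Delta$, and let $c$ extend $c_0$.

We claim that $S$ is the union of the sets $F z$ on which $c$ is identically $1$. One inclusion is clear. Suppose that $c = 1$ on $F z$. Since $F z$ meets $D$, it meets $M \cup S \subseteq K M$. So $F z \subseteq F^2 K M \subseteq \Delta$, and therefore $F z \subseteq M \cup S$. If $F z$ contained some $m \in M$, then $F z \subseteq F^2 m$, so $F z = \{m\}$ by (\ref{eq:marker}). This would give $z = m$ and $F m = \{m\}$, although $m$ fits. Thus $F z \subseteq S$.

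It follows that $S \in \sG(c)$. Since $M \subseteq K S \subseteq \Delta$, we have $M = (K S \cap c^{-1}(1)) \setminus S \in \sG(c)$. Finally $t$ is $\sG(c)$-measurable by (\ref{eq:marker}).
\end{proof}

The next two lemmas work for all ergodic measures at once. Assume that $\E(X) \neq \varnothing$. Call a countably generated invariant $\sigma$-algebra $\cF$ \emph{admissible} if $e$ is $\cF$-measurable and every $\mu \in \E(X)$ is non-atomic on $\cF$.

\begin{lem} \label{lem:split}
Let $\cF$ be admissible and $R \in \cF$. Let $t_n : \E(X) \to [0, 1]$ satisfy $\sum_n t_n(\mu) \leq \mu(R)$ for all $\mu$. Then there are disjoint sets $R_n \subseteq R$ in $\cF$ with $\mu(R_n) = t_n(\mu)$ for all $\mu \in \E(X)$.
\end{lem}

\begin{proof}
Let $u : X \to [0, 1]$ generate $\cF$, and put $v(x) = e(x)(\{y \in R : u(y) \leq u(x)\})$. This function is $\cF$-measurable. As $u_* \mu$ has no atoms, $v$ pushes $\mu|_R$ to Lebesgue measure on $[0, \mu(R)]$. Let $R_n$ be the set of $x \in R$ with $\sum_{i < n} t_i(e(x)) \leq v(x) < \sum_{i \leq n} t_i(e(x))$.
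\end{proof}

By Lemmas \ref{lem:split} and \ref{lem:match}, for each $N$ there are $Q \in \cF$ and $\cF$-expressible maps $\theta_1, \ldots, \theta_N : Q \to R$ whose ranges are disjoint and cover $R$ up to a null set. We say that $R$ is \emph{cut into blocks} of length $N$ with base $Q$.

\begin{lem} \label{lem:code}
Let $\cF$ be admissible, $R \in \cF$, and $d \geq 2$. Let $\gamma : X \to \N$ satisfy $\sH_\mu(\gamma \mid \cF) < \mu(R) \log d$ for all $\mu \in \E(X)$. Then there is $f : R \to \{0, \ldots, d-1\}$ such that $\gamma$ agrees off a null set with a $\sG(f) \vee \cF$-measurable map.
\end{lem}

\begin{proof}
Let $\eta_n$ be increasing finite partitions generating $\cF$, and put
$$P_i(x) = \liminf_n \frac{e(x)(\gamma^{-1}(i) \cap \eta_n(x))}{e(x)(\eta_n(x))},$$
where $0/0 = 0$. These functions are $\cF$-measurable and $\sum_i P_i \leq 1$. By martingale convergence, $P_i$ is a version of $\mu(\gamma = i \mid \cF)$ for every $\mu \in \E(X)$. So $\sH_\mu(\gamma \mid \cF) = \int -\log P_{\gamma(x)}(x) \, d\mu$, which is Borel in $\mu$. Treating countably many invariant sets from $\cF$ separately, we may assume that one $N$ satisfies $\sH_\mu(\gamma \mid \cF) / \log d + 2/N < \mu(R)$ for all $\mu$.

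Cut $X$ into blocks of length $N$ with base $Q$. For $x \in Q$ and $w \in \N^N$, put $P(x, w) = \prod_j P_{w_j}(\theta_j x)$. Using a fixed enumeration of $\N^N$, lay out consecutive half-open intervals of lengths $P(x, w)$ in $[0, 1)$. If $P(x, w) > 0$, its interval contains a $d$-adic interval of length $d^{-\ell}$, where $\ell = \lceil -\log_d P(x, w) \rceil + 1$. Let $\kappa(x, w)$ be the word of length $\ell$ naming the leftmost one. This is the Shannon--Fano--Elias code. It is $\cF$-measurable in $x$, and for fixed $x$ no codeword is a prefix of another.

Put $w(x) = (\gamma(\theta_j x))_{j \leq N}$ and $\kappa(x) = \kappa(x, w(x))$. The latter is defined off a null subset of $Q$. Let $B_n = \{x \in Q : |\kappa(x)| \geq n\}$. Since $\mu(Q) = 1/N$,
$$\sum_{n \geq 1} \mu(B_n) = \int_Q |\kappa(x)| \, d\mu \leq \frac{\sH_\mu(\gamma \mid \cF)}{\log d} + \frac{2}{N} < \mu(R).$$
Recursively, let $\psi_n$ be given by Lemma \ref{lem:match} for $B_n$ and $R \setminus \bigcup_{m < n} \rng\, \psi_m$. Then $\psi_n$ is $\sG(R, B_1, \ldots, B_n)$-expressible and is defined off a null subset of $B_n$. Let $f(\psi_n x)$ be the $n$th letter of $\kappa(x)$, and put $f = 0$ elsewhere on $R$.

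Let $\Sigma$ be the invariant $\sigma$-algebra generated by $\sG(f) \vee \cF$ and the null sets. It contains $B_1$, which differs from $Q$ by a null set. Suppose that it contains $B_1, \ldots, B_n$. Then $\psi_1, \ldots, \psi_n$ are $\Sigma$-expressible, so the first $n$ letters of $\kappa(x)$ are $\Sigma$-measurable on $B_n$. A point $x \in B_n$ lies outside $B_{n+1}$ exactly when these letters form a codeword $\kappa(x, w)$, and in that case $w = w(x)$. So $B_{n+1} \in \Sigma$, and $w(x)$ is $\Sigma$-measurable on $B_n \setminus B_{n+1}$. By induction $w(x)$ is $\Sigma$-measurable on $Q$, and hence $\gamma$ is $\Sigma$-measurable.
\end{proof}

We will need to combine countably many generators without adding labels. Fix an equivariant map $\rho : X \to Z$ and probability vectors $p^\mu$ on $\Lambda$, for $\mu \in \E(X)$. Call $c : X \to \Lambda$ \emph{suitable} if $(\pi_c, \rho)$ is injective and $c$ has distribution $p^\mu$ under every $\mu \in \E(X)$. For an invariant set $X'$, let $G$ act on $X' \times \N$ through the first coordinate, and pull $\rho$ and $p^\mu$ back to this space. The following argument is an instance of the absorption law for cardinal algebras \cite{Ta}.

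\begin{lem} \label{lem:glue}
Suppose that $X$ is a countable union of invariant sets $X_n$ and that each $X_n \times \N$ has a suitable labeling. Then $X$ has a suitable labeling.
\end{lem}

\begin{proof}
We may take the $X_n$ to be disjoint. Put $U = \Lambda^G \times Z$, and let $\Phi_n : X_n \times \N \to U$ be the given embeddings. Define $s_n : U \to U$ by $s_n(\Phi_n(x, j)) = \Phi_n(x, j+1)$, and as the identity off the range of $\Phi_n$. This is an equivariant injection which preserves the $Z$-coordinate, and its range misses $\Phi_n(X_n \times \{0\})$. An ergodic measure on $U$ is carried either by one of the sets $\Phi_n(X_n \times \{j\})$ or by the complement of their union. In both cases $s_n$ preserves the distribution of the label at the identity.

For $x \in X_n$ put $\Psi(x) = s_0 \circ \cdots \circ s_{n-1}(\Phi_n(x, 0))$. The sets $\Psi(X_n)$ are pairwise disjoint, so $\Psi$ is an equivariant injection. The label of $\Psi(x)$ at the identity defines a suitable labeling.
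\end{proof}

We turn to compressible actions. The difficulty is that a compression may take infinitely many sets to describe, and a factor which forgets some of them may acquire invariant measures. We first obtain a generator of bounded size.

\begin{prop} \label{prop:four}
If $G \acts X$ is compressible, then there are four sets whose translates separate the points of $X$.
\end{prop}

\begin{proof}
We may assume that $X \neq \varnothing$. The action is aperiodic, so $G$ is infinite. Call an invariant subset of $X$ \emph{tame} if it has an equivariant map into an invariant null subset of $(2^G)^3$. Countable unions of tame sets are tame.

It suffices to show that $X$ is tame. Indeed, suppose that $\Phi : X \to C$ witnesses this. Apply (F2) to $C$ and lift, to get $\sG(\Phi)$-expressible maps $\theta_n : X \to X$ with disjoint ranges. Let the sets $B_n$ separate points, and put $B = \bigcup_n \theta_n(B_n)$. Then $B_n = \theta_n^{-1}(B) \in \sG(\Phi, B)$, and $\sG(\Phi)$ is generated by the translates of three sets. In proving that $X$ is tame, we may discard countably many tame sets.

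Let $e$ be the map from (F1) for the shift $2^G$, and put $m(z) = e(z)(\{y : y(1) = 1\})$. For a point $x$ and a set $A$ in any $G$-space, put $m_x(A) = m(\pi_A(x))$. This is an invariant function of $x$, and it depends only on $A \cap G x$. Moreover
\begin{equation} \label{eq:density}
m_x(\phi^{-1}(A)) = m_{\phi(x)}(A), \qquad m_x(A) = \nu(A) \text{ for $\nu$-almost every } x,
\end{equation}
whenever $\phi$ is equivariant and $\nu$ is ergodic.

\underline{Step 1}: \emph{Large sets with empty intersection.} By (F2) there are injections $x \mapsto g_0(x) x$ and $x \mapsto g_1(x) x$ of $X$ with disjoint ranges. Let $\cA$ be a countable invariant algebra containing the level sets of $g_0$ and $g_1$. For $A, B \in \cA$ and $g \in G$, consider the identities
$$m_x(A \cup B) + m_x(A \cap B) = m_x(A) + m_x(B), \qquad m_x(g A) = m_x(A).$$
By (\ref{eq:density}), the set where they fail is the preimage under $(\pi_A, \pi_B, \pi_\varnothing)$ of an invariant null set. We discard all of these tame sets. Also $m_x(\varnothing) = 0$ and $m_x(X) = 1$, since the point masses at the constant configurations are ergodic. So each $m_x$ is now an invariant finitely additive probability measure on $\cA$.

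Let $U_n$ be the set of $x$ for which $g_0(x)$ or $g_1(x)$ is not among the first $n$ elements of $G$. These sets lie in $\cA$ and decrease to $\varnothing$. The set $X \setminus U_n$ is finitely equidecomposable within $\cA$ with each of two disjoint sets, so $m_x(U_n) \geq 1/2$.

For $j \geq 1$ choose $0 < \epsilon_j < 1/2$ with $\sH(\epsilon_j, 1 - \epsilon_j) < 2^{-j-1} \log 2$. Choose invariant Borel functions $n_1 < n_2 < \cdots$ on $X$ with $m_x(U_{n_j(x)}) < \inf_n m_x(U_n) + \epsilon_j$. Put $V_j = \{x : x \in U_{n_j(x)}\}$ and $D_j = V_j \setminus V_{j+1}$. The sets $V_j$ decrease to $\varnothing$, and for all $x$
$$m_x(V_j) \geq 1/2, \qquad m_x(D_j) < \epsilon_j.$$

\underline{Step 2}: \emph{Coding all of the $V_j$ by three sets.} Let $Y$ be the aperiodic part of $2^G$, let $\pi : X \to Y$ be given by (F6), and let $R_0, R_1, \ldots$ be a dyadic sequence in $Y$. For $j \geq 1$ put
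$$Z_j = Y \times \{z \in 2^G : m(z) < \epsilon_j\}, \qquad \phi_j = (\pi, \pi_{D_j}) : X \to Z_j.$$
The space $Z_j$ carries invariant probability measures. Let $e_j$ be its map from (F1). The $\sigma$-algebra $\cF_j$ generated by $e_j$ and the first coordinate is admissible. By (\ref{eq:density}), the set $D_j' = \{(y, z) \in Z_j : z(1) = 1\}$ has measure less than $\epsilon_j$ for every ergodic measure on $Z_j$. So Lemma \ref{lem:code} gives $A_j' \subseteq Z_j \cap (R_j \times 2^G)$ such that $D_j'$ agrees with a member of $\sG(A_j') \vee \cF_j$ off an invariant null set. The preimage of this null set under $\phi_j$ is tame, and we discard it, for every $j$.

Put $A_j = \phi_j^{-1}(A_j') \subseteq \pi^{-1}(R_j)$. By Lemma \ref{lem:inv} there is $A_0 \subseteq \pi^{-1}(R_0)$ such that all of the maps $e_j \circ \phi_j$ are $\sG(\pi, A_0)$-measurable. Put $A = \bigcup_{j \geq 0} A_j$ and $\Phi = (\pi, \pi_A, \pi_{V_1})$. Then $\sG(\Phi)$ contains each $A_j = A \cap \pi^{-1}(R_j)$ and each $\phi_j^{-1}(\cF_j)$. So it contains each $D_j = \phi_j^{-1}(D_j')$, and hence each $V_j$.

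\underline{Step 3}: \emph{The range of $\Phi$ lies in a null set.} Write $V_j = \Phi^{-1}(V_j')$. Replacing $V_j'$ by $\bigcap_{i \leq j} V_i' \setminus \bigcap_i V_i'$, we may assume that the $V_j'$ decrease to $\varnothing$. By (\ref{eq:density}), $\Phi$ maps into the invariant set
$$C = \{z \in (2^G)^3 : m_z(V_j') \geq 1/2 \text{ for all } j\}.$$
An ergodic measure $\nu$ carried by $C$ would satisfy $\nu(V_j') \geq 1/2$ for all $j$, which is impossible. So $C$ is null and $X$ is tame.
\end{proof}

To reach two labels, we apply this proposition to an induced action. Call $Q \subseteq X$ \emph{full} if it meets every orbit and has infinite measure for every non-zero invariant $\sigma$-finite measure. A compressible space is full in itself. Fullness is preserved on restricting to an invariant subset and on taking the product with $\N$. If finitely many images of $B$ under expressible maps cover a full set, then $B$ is full.

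\begin{lem} \label{lem:full}
Let $Q \subseteq X$ be full.
\begin{enumerate}
\item[\rm (i)] If $Q \subseteq B_1 \cup \cdots \cup B_n$, then $X$ is partitioned into invariant sets $X_i$ with $B_i \cap X_i$ full in $X_i$.
\item[\rm (ii)] There are $A_1, \ldots, A_4 \subseteq Q$ such that $\sG(Q, A_1, \ldots, A_4)$ is the Borel $\sigma$-algebra.
\end{enumerate}
\end{lem}

\begin{proof}
(i). By induction we may take $n = 2$. Apply Lemma \ref{lem:match} to $B_1$ and $B_2$, and put $X_1 = G(B_1 \setminus \dom\, \theta)$ and $X_2 = X \setminus X_1$. Then $Q$ is covered by $B_1 \cup \theta(B_1)$ on $X_1$, and by $B_2 \cup \theta^{-1}(B_2)$ on $X_2$.

(ii). To each $g \in G$ we associate four $\sG(Q)$-expressible bijections of $Q$. The first acts as $g$ on the $g$-invariant set $\{x \in Q : g \pi_Q(x) = \pi_Q(x)\}$ and fixes all other points. By (F4), $\{z \in 2^G : g z \neq z\}$ is a union of three sets $B$ with $g B \cap B = \varnothing$. For each of them, take the involution exchanging $x$ and $g x$ for $x \in Q \cap g^{-1} Q \cap \pi_Q^{-1}(B)$.

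These bijections generate a countable group $\Gamma$, whose orbits are the intersections of the $G$-orbits with $Q$. By (F3) and fullness, $\Gamma \acts Q$ is compressible. Let $A_1, \ldots, A_4$ be given by Proposition \ref{prop:four} for this action. Their $\Gamma$-translates lie in $\sG(Q, A_1, \ldots, A_4)$. So this $\sigma$-algebra contains all Borel subsets of $Q$, and hence of $G Q = X$.
\end{proof}

We can now prove the result announced by Hochman and Seward.

\begin{prop} \label{prop:two}
Every compressible action has a $2$-generator.
\end{prop}

\begin{proof}
For a finitely generated subgroup $H \leq G$, put $W_H = \{x : |H x| > 60\}$ and $P_H = X \setminus W_H$. We first treat two special cases.

\underline{Case 1}: \emph{The points fitting some frame form a full set.} A maximal marker set $M$ for this frame is then full. Apply Lemma \ref{lem:full}(ii) to $M$, and then Lemma \ref{lem:marker} with $D = X$.

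\underline{Case 2}: \emph{For some $H$ the set $P = P_H$ is full, and the orbit of every $\pi_P(x)$ contains infinitely many $z$ with $z(1) = 1$.} Give the $H$-orbits the path metric of a finite generating set. By (F4), take a maximal set $A \subseteq W_H$ whose points are at mutual distance greater than $120$. It meets every $H$-orbit in $W_H$.

Let $c : X \to \{0, 1\}$ be any labeling which equals the indicator of $A$ on $W_H$. Let $n(x)$ be the number of distinct functions $h \mapsto c(h y)$ on $H$, as $y$ ranges over $H x$. Then $n$ is $\sG(c)$-measurable, and $n \leq 60$ on $P$. Now let $x \in W_H$. If $H x$ contains just one point of $A$, then these functions are all distinct. If it contains two, then the first $61$ vertices of a geodesic between them have distances $0, \ldots, 60$ from $A$, and so give distinct functions. In both cases $n(x) > 60$. Therefore $P \in \sG(c)$.

Apply (F5) to the set $\{z : z(1) = 1\}$, within the orbits of $2^G$ which meet it infinitely often, and lift along $\pi_P$. This gives $Q \in \sG(P)$ and $\sG(P)$-expressible maps $\theta_1, \ldots, \theta_4$ on $Q$ whose ranges partition $P$. So $Q$ is full. Take $A_1, \ldots, A_4$ from Lemma \ref{lem:full}(ii), and let $c$ be the indicator of $A \cup \bigcup_i \theta_i(A_i)$. Then $\sG(c)$ contains $P$, and hence $Q$ and each $A_i$. So $c$ is a generator.

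Both cases are preserved by taking the product with $\N$. By Lemma \ref{lem:glue}, it remains to cover a compressible $X$ by countably many invariant sets, each falling under one of the cases. As orbits are infinite, we may assume that $W = W_H$ meets every orbit for one fixed $H$. Let $J \ni 1$ be a finite symmetric generating set of $H$.

There are finitely many frames such that each $x \in W$ fits one of them. Indeed, choose $s \in J$ with $s x \neq x$, and put $F = \{1, s, s^{-1}\}$ and $K_0 = F^2$. For $1 \leq i \leq 16$ put $K_i = K_{i-1} \cup \{u_i\}$, where $u_i \in J^{60}$ and $u_i x \notin F K_{i-1} x$. This is possible because $|F K_{i-1}| \leq 3 \cdot 20 < |J^{60} x|$.

By Lemma \ref{lem:full}(i), after removing finitely many invariant sets falling under Case 1, we may assume that $P = P_H$ is full. For finite $T \subseteq G$ let $X_T = \{x : G x \subseteq T W\}$. Then $W \cap X_T$ is full in $X_T$, so $X_T$ is a finite union of invariant sets falling under Case 1. Finally, suppose that the orbit of $\pi_P(x)$ has only finitely many $z$ with $z(1) = 1$. Each of them has a translate with $0$ at the identity, since $W$ meets $G x$. So $x$ lies in some $X_T$. Thus $X \setminus \bigcup_T X_T$ falls under Case 2.
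\end{proof}

We return to actions with invariant measures. The definition of Rokhlin entropy provides a good partition for each $\mu$, but not a Borel choice of one. We replace it by a sequence of finite partitions drawn from a fixed countable list. The quantities $s_n$ below are modeled on the inverse limit formula of \cite{S2, AS}.

\begin{lem} \label{lem:select}
Assume the hypotheses of Theorem \ref{thm:main} and that $\E(X) \neq \varnothing$. There are labelings $\gamma_1, \gamma_2, \ldots$ which, together with $e$, separate points, and for which the functions
$$b_i(\mu) = \sH_\mu(\gamma_i \mid \sG(\gamma_1, \ldots, \gamma_{i-1}) \vee \cZ)$$
are Borel and satisfy $\sum_i b_i(\mu) < \sH(p^\mu)$ for every $\mu \in \E(X)$.
\end{lem}

\begin{proof}
Let $\xi_0 \leq \xi_1 \leq \cdots$ be finite partitions separating points, with $\xi_0$ trivial. Put $\Sigma_n = \sG(\xi_n) \vee \cZ$. Let $\beta$ range over the countably many coarsenings of the $\xi_l$, and put
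\begin{equation} \label{eq:select}
s_n(\mu) = \sup_m \inf_\beta \Big( \sH_\mu(\beta \mid \Sigma_n) + \sH_\mu(\xi_m \mid \sG(\beta) \vee \Sigma_n) \Big).
\end{equation}
The entropy of a finite partition given a countably generated $\sigma$-algebra is Borel in $\mu$. Hence so is $s_n$.

Fix $\mu$, and a partition $\alpha$ which generates together with $\cZ$ modulo $\mu$ and has $\sH_\mu(\alpha \mid \cZ) < \sH(p^\mu)$. For any $m$, we can make $\sH_\mu(\xi_m \mid \bigvee_{t \in T} t \alpha' \vee \cZ)$ arbitrarily small by choosing a finite coarsening $\alpha'$ of $\alpha$ and a finite $T \subseteq G$. Approximating $\alpha'$ in measure by partitions $\beta$ with the same number of pieces, we get $s_n(\mu) \leq \sH_\mu(\alpha \mid \Sigma_n)$. Therefore $s_0(\mu) < \sH(p^\mu)$. Also $s_n(\mu) \to 0$, because $\sH_\mu(\alpha \mid \Sigma_0)$ is finite and the $\Sigma_n$ increase to the Borel $\sigma$-algebra.

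Put $\eta = \frac{1}{4} \min(1, \sH(p^\mu) - s_0(\mu))$ and $n_0 = 0$. For $j \geq 1$, let $n_j > n_{j-1}$ be least with $s_{n_j}(\mu) < 2^{-j} \eta$. For $j \geq 0$, let $\beta_j$ be the first $\beta$ for which the bracket in (\ref{eq:select}), with $n = n_j$ and $m = n_{j+1}$, is less than $s_{n_j}(\mu) + 2^{-j} \eta$. These choices are Borel in $\mu$. Let $\gamma_i(x)$ be the index of the piece containing $x$ in the $i$th term of the sequence
$$\beta_0, \ \xi_{n_1}, \ \beta_1, \ \xi_{n_2}, \ \ldots$$
chosen for $\mu = e(x)$. These labelings separate the points of each fiber of $e$. The $b_i$ are Borel, and $\sum_i b_i(\mu) \leq s_0(\mu) + 3 \eta < \sH(p^\mu)$.
\end{proof}

One obstacle remains. Lemma \ref{lem:marker} lets us read what is stored on $M$, but it prescribes the labels on a much larger set $\Delta$. We must locate $\Delta$ before we can read anything written outside it. We will do this through a chain of sets of geometrically increasing measure, storing the part of $\Delta$ in each one within the free space of the one before.

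\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\cZ = \sG(\rho)$ for an equivariant $\rho : X \to (2^\N)^G$. We seek a suitable labeling. By Proposition \ref{prop:two} we may assume that $\E(X) \neq \varnothing$. Take $\gamma_i$ and $b_i$ from Lemma \ref{lem:select}, and put $b = \sum_i b_i$.

We first choose parameters for a single $\mu \in \E(X)$. By truncating and perturbing $p^\mu$, we find a finitely supported rational probability vector $q$ on $\Lambda$ and a rational $0 < \lambda < 1$ such that $b(\mu) < \lambda \sH(q)$, and $\lambda q_a < p_a^\mu$ whenever $q_a > 0$. Let $\mathcal{W} \subseteq \Lambda^N$ be the set of words in which each $a$ occurs exactly $N q_a$ times, and let $d = |\mathcal{W}|$. By Stirling's formula, there are integers $N$ and $L$ with
\begin{equation} \label{eq:par1}
b(\mu) < \frac{\lambda}{N} \log d, \qquad \lambda q_a + \frac{2}{L} \leq p_a^\mu \ \text{ whenever } q_a > 0.
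\end{equation}
The support of $q$ has at least two elements, and we name two of them $0$ and $1$. Summing over the support gives $\lambda + 4/L \leq 1$, and in particular $L \geq 4$. Choose a rational $0 < \epsilon < 1/L$ with $\sH(\epsilon, 1 - \epsilon) < (\log 2) / (2L)$.

Given $l \geq 2$ and a finite symmetric $F_0 \ni 1$, use (F4) to fix a maximal subset of $\{x : |F_0 x| \geq l\}$ for which the sets $F_0 x$ are pairwise disjoint. It has measure at most $1/l$. Let $D$ be its union with $\{x : |F_0 x| < l\}$, and put $F = F_0^2$. Then $D$ meets every set $F x$. By aperiodicity we can choose $l$ and $F_0$ so that $\mu(D) < \epsilon / 2$. Each point outside $D$ is moved by $F$ and has infinite orbit, so it fits some frame beginning with $F$. Fix a maximal marker set for every frame. For one of these frames the marker set $M_0$ has positive measure. So for some $n \geq 1$
\begin{equation} \label{eq:par2}
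\mu(D) < \frac{\epsilon}{2}, \qquad L^{-n} \leq \min \Big( \mu(M_0), \frac{\epsilon}{2 |K|^2} \Big).
\end{equation}

There are only countably many choices of these parameters, and each satisfies (\ref{eq:par1}) and (\ref{eq:par2}) for a Borel set of $\mu$. Taking preimages under $e$, we partition $X$ into countably many invariant sets $X'$, on each of which one choice works for all ergodic measures. We prove the following.

\smallskip
\emph{Claim. If one choice of parameters works for all ergodic measures, then there is a labeling which is suitable off an invariant null set.}
\smallskip

The claim implies the theorem. Indeed, all of the data above pull back to $X' \times \N$, where we take $e(x, j) = e(x) \times \delta_j$. Apply the claim there. The projection $X''$ of the exceptional set to $X'$ is an invariant null set, and $(X' \setminus X'') \times \N$ has a suitable labeling. So does $X'' \times \N$, by Proposition \ref{prop:two}. Lemma \ref{lem:glue} then applies.

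We prove the claim in four steps. We discard invariant null sets freely, and every statement about $\mu$ is made for all $\mu \in \E(X)$.

\underline{Step 1}: \emph{An admissible $\sigma$-algebra stored on the markers.} The Borel $\sigma$-algebra is admissible, so Lemma \ref{lem:split} gives $M \subseteq M_0$ with $\mu(M) = L^{-n}$. Put $\Delta = D \cup K^2 M$. Then $\mu(\Delta) < \epsilon$. We may assume that $M$ meets every orbit.

Let $B$ be as in (F6). For each $x$, the orbit of $\pi_C(x)$ is infinite for at least one set $C$ among $M$ and the sets $M \cap g B$, $g \in G$. Suppose not. As $\pi_M(x)$ has finite orbit, we have $G x \subseteq T M$ for some finite $T$. So $B$ agrees on $G x$ with $\bigcup_{t \in T} t (M \cap t^{-1} B)$. Then $\pi_B(x)$ is fixed by an intersection of finitely many subgroups of finite index, which is a contradiction. Using the first such $C$ on each orbit, we get $A_1 \subseteq M$ such that every $\pi_{A_1}(x)$ has infinite orbit.

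Put $\pi = (\pi_M, \pi_{A_1})$. The measure $\pi_* \mu$ is ergodic and non-atomic, and it gives positive measure to $R = \{(y, z) : y(1) = 1\}$. By recurrence, almost every orbit meets $R$ in an infinite set. After discarding a null set, we may apply Lemma \ref{lem:inv} to $e$. We obtain $A_2 \subseteq M$ such that $\cF = \sG(M, A_1, A_2)$ is admissible.

\underline{Step 2}: \emph{Coding $\Delta$.} There are sets $X = Q_0 \supseteq Q_1 \supseteq \cdots \supseteq Q_{n+1}$ in $\cF$ with
$$\mu(Q_j) = L^{-j}, \qquad \mu(\Delta \cap Q_j) \leq \epsilon L^{-j}.$$
To get $Q_{j+1}$, split $Q_j$ into $L$ parts of equal measure. On each fiber $e^{-1}(\mu)$, keep the first part whose intersection with $\Delta$ has least $\mu$-measure. Put $\Delta_j = \Delta \cap Q_j$. Then
$$\sH_\mu(\Delta_j \mid \cF) \leq L^{-j} \sH(\epsilon, 1 - \epsilon) < \tfrac{1}{2} L^{-j-1} \log 2.$$
Since $\mu(M) = L^{-n}$, Lemma \ref{lem:code} gives $A_3 \subseteq M$ with $\Delta_n \in \sG(A_3) \vee \cF$ modulo null sets. For $0 \leq j < n$ put
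$$R_j = Q_{j+1} \setminus (Q_{j+2} \cup \Delta_{j+1}) \in \sG(\Delta_{j+1}) \vee \cF.$$
These are disjoint subsets of $Q_1 \setminus \Delta$, and $\mu(R_j) \geq (1 - 1/L - \epsilon) L^{-j-1} \geq \frac{1}{2} L^{-j-1}$. So Lemma \ref{lem:code} gives $f_j : R_j \to \{0, 1\}$ with
\begin{equation} \label{eq:chain}
\Delta_j \in \sG(f_j, \Delta_{j+1}) \vee \cF \quad \text{modulo null sets}.
\end{equation}
Define $c$ on $\Delta$ by Lemma \ref{lem:marker}, using $A_1, A_2, A_3$ and $A_4 = \varnothing$. Put $c = f_j$ on $R_j$.

\underline{Step 3}: \emph{Coding the $\gamma_i$.} Put $\cF' = \sG(\Delta) \vee \cF$. As $\mu(\Delta \cup Q_1) < 2/L$, there is $\Omega \in \cF'$ which is disjoint from $\Delta \cup Q_1$ and has $\mu(\Omega) = \lambda$. Cut $\Omega$ into blocks of length $N$, with base $Q \in \cF'$ and $\cF'$-expressible maps $\theta_1, \ldots, \theta_N$. By (\ref{eq:par1}) and Lemma \ref{lem:split}, there are disjoint sets $\Omega_i \subseteq Q$ in $\cF'$ with $b_i(\mu) < \mu(\Omega_i) \log d$. Apply Lemma \ref{lem:code} on each $\Omega_i$, and extend the resulting maps to $f : Q \to \mathcal{W}$. Then, modulo null sets, each $\gamma_i$ is measurable with respect to
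\begin{equation} \label{eq:data}
\sG(f, \gamma_1, \ldots, \gamma_{i-1}) \vee \cF' \vee \cZ.
\end{equation}
For $x \in Q$, let $c(\theta_r x)$ be the $r$th letter of $f(x)$.

So far we have used only labels $a$ with $q_a > 0$, each on a set of measure at most $\lambda q_a + 2/L \leq p_a^\mu$. By Lemma \ref{lem:split}, we can extend $c$ to all of $X$ so that its distribution is exactly $p^\mu$.

\underline{Step 4}: \emph{Decoding.} Let $\Sigma$ be generated by $\sG(c) \vee \cZ$ and the null sets. By Lemma \ref{lem:marker}, $\Sigma$ contains $\cF$ and $A_3$, and hence $\Delta_n$. If $\Delta_{j+1} \in \Sigma$, then $R_j \in \Sigma$ and $f_j = c|_{R_j}$ is $\Sigma$-measurable, so $\Delta_j \in \Sigma$ by (\ref{eq:chain}). Thus $\Delta = \Delta_0 \in \Sigma$ and $\cF' \subseteq \Sigma$. It follows that $f$ is $\Sigma$-measurable. By (\ref{eq:data}) and induction, so is every $\gamma_i$. The $\gamma_i$ and $e$ separate points, so $(\pi_c, \rho)$ is injective off an invariant null set. This proves the claim.

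For the last assertion of the theorem, take $\cZ$ trivial, $|\Lambda| = k$, and each $p^\mu$ uniform.
\end{proof}

To deduce Theorem \ref{thm:finite} we need a uniform entropy bound, and we must handle the finite orbits.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
A finite Borel generator is generating for every invariant measure, so one direction is clear. Assume that every invariant probability measure has a generating partition of finite entropy.

There is $k \geq 2$ such that each of these measures has a generating partition of entropy less than $\log k$. Otherwise, choose $\mu_n$ whose generating partitions all have entropy at least $4^n$, and put $\mu = \sum_{n \geq 1} 2^{-n} \mu_n$. A partition $\alpha$ which is generating for $\mu$ is generating for each $\mu_n$. By concavity $\sH_\mu(\alpha) \geq 2^{-n} \sH_{\mu_n}(\alpha) \geq 2^n$ for all $n$, contrary to the assumption. By Theorem \ref{thm:main}, the union of the infinite orbits has a $k$-generator.

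Let $H \leq G$ have finite index $n$, and put $X_H = \{x : \Stab(x) = H\}$. Let $g_1, \ldots, g_n$ be the first representatives of the left cosets of $H$ in a fixed enumeration of $G$. We show that $|X_H| \leq k^n$. If $\nu$ is uniform on a non-empty finite set $S \subseteq X_H$, then $\mu = \frac{1}{n} \sum_i g_i \nu$ is invariant. Take $\alpha$ generating for $\mu$ with $\sH_\mu(\alpha) < \log k$. The map $x \mapsto (\alpha(g_i x))_{i \leq n}$ is injective on $S$, so
$$\log |S| \leq \sum_i \sH_{g_i \nu}(\alpha) \leq n \sH_\mu(\alpha) < n \log k.$$

Fix a Borel linear order on $X$, and let $M$ consist of the least points of the finite orbits. For $m \in M$ with stabilizer $H$, write the number of predecessors of $m$ in $X_H$ with $n$ digits in base $k$. This number is a Borel function of $m$, since the sets $X_H$ are the classes of a finite Borel equivalence relation. Label $g_i m$ by the $i$th digit, together with one bit recording membership in $M$. The itinerary of $m$ determines $H = \{g : g m \in M\}$, then the digits, and then $m$. This gives a $2k$-generator on the union of the finite orbits, and hence a $3k$-generator on $X$.
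\end{proof}

\section{Sharpness of the entropy bound} \label{sec:sharp}

We first examine the measures on $k^G$ whose Rokhlin entropy is $\log k$. For free actions the next lemma follows from \cite[Theorem 1.3]{S2}. We adapt that argument to allow stabilizers, using a random choice of sets in the manner of Ab\'ert and Weiss \cite{AW}. We will need the following form of sub-additivity \cite[Corollary 1.4]{S1}: if $\mu$ is ergodic and non-atomic and $\alpha \vee \beta$ is generating for $\mu$, then
\begin{equation} \label{eq:subadd}
\rh(\mu) \leq \sH_\mu(\beta) + \sH_\mu(\alpha \mid \sG(\beta)).
\end{equation}

\begin{lem} \label{lem:critical}
A non-atomic measure $\mu \in \E(k^G)$ with $\rh(\mu) = \log k$ is determined, among such measures, by the distribution of $\Stab(x)$. If the stabilizers are almost surely trivial, then $\mu = u_k^G$.
\end{lem}

\begin{proof}
Put $c(x) = x(1)$, and $c_T(x) = (c(t x))_{t \in T}$ for finite $T \ni 1$. Let $T' \supseteq T^{-1} T$ be finite, and let $S \subseteq T'$ satisfy $S \cap T^{-1} T = \{1\}$. Put $B = \{x : \Stab(x) \cap T' = S\}$. We show that if $\mu(B) > 0$, then $c_T$ is uniformly distributed on $B$. This suffices. Indeed, given a finite $T_0 \ni 1$, take $T' = T_0^{-1} T_0$. For each value of $\Stab(x) \cap T'$, let $T \subseteq T_0$ contain $1$ and represent each point of $T_0 x$ once. The distribution of $c_{T_0}$ is then determined by that of $\Stab(x) \cap T'$.

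For a set $C$ with conditional measure $\mu_C$, put
$$\delta(C) = \mu(C) \big( |T| \log k - \sH_{\mu_C}(c_T) \big),$$
with $\delta(C) = 0$ if $\mu(C) = 0$. This function is continuous on the measure algebra. By concavity it is sub-additive on disjoint unions. Suppose that $\delta(B) > 0$, and let $\eta > 0$ be small.

We first find a set $A$ with
\begin{equation} \label{eq:random}
\mu(A) + \mu \big( \{x : \Stab(\pi_A(x)) \cap T' \neq \Stab(x) \cap T'\} \big) \leq 3 \eta.
\end{equation}
Put $r = \eta^2 + (1 - \eta)^2$, and choose $n$ with $|T'| r^{n/2} < \eta$. Almost every orbit is infinite. So there are a finite $E \subseteq G$ and a finite partition $\xi$ such that, for $x$ outside a set of measure $\eta$, we have $|E x| \geq n$ and $\xi$ separates the points of $E T' x$. Form $A$ by including each piece of $\xi$ independently with probability $\eta$.

Fix such an $x$, and $g \in T'$ with $g x \neq x$. The edges $\{h x, h g x\}$, $h \in E$, span at least $n$ vertices, and each component has at least two. If $g$ fixes $\pi_A(x)$, then the indicator of $A$ is constant on every component. For a component of size $s$ this has probability $\eta^s + (1 - \eta)^s \leq r^{s/2}$. So $g$ fixes $\pi_A(x)$ with probability at most $r^{n/2}$. The left side of (\ref{eq:random}) therefore has expectation at most $3 \eta$, and the required $A$ exists.

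Let $Y = \{y \in 2^G : \Stab(y) \cap T' = S\}$. By (\ref{eq:random}), we have $\delta(\pi_A^{-1}(Y)) \geq \delta(B) / 2$ when $\eta$ is small. By (F4), $Y$ splits into $|T|^2$ sets, on each of which the sets $T y$ are pairwise disjoint. The preimage $C \in \sG(A)$ of one of them satisfies $\delta(C) \geq \delta(B) / (2 |T|^2)$. The sets $t C$, $t \in T$, are disjoint, since $S \cap T^{-1} T = \{1\}$. Let $\alpha$ be the labeling which equals $c_T$ on $C$, is constant on $T C \setminus C$, and equals $c$ off $T C$. Then $c$ is $\sG(A, \alpha)$-measurable, and
$$\sH_\mu(\alpha \mid \sG(A)) \leq \mu(C) \sH_{\mu_C}(c_T) + (1 - |T| \mu(C)) \log k = \log k - \delta(C).$$
So (\ref{eq:subadd}) gives $\rh(\mu) \leq \sH(3 \eta, 1 - 3 \eta) + \log k - \delta(B) / (2 |T|^2)$. For small $\eta$ this is less than $\log k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) $\Rightarrow$ (ii). Theorem \ref{thm:main} applies to $X \times \N$, so $k^G \cong (X \times \N) \sqcup X'$ for some $X'$. Adding one more copy of $X$ does not change the isomorphism type of the right side.

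(ii) $\Rightarrow$ (iii). We have $X \sqcup X \sqcup k^G \cong k^G$.

(iii) $\Rightarrow$ (i). Suppose that $\mu \in \E(X)$ has $\rh(\mu) \geq \log k$. Its two copies give distinct non-atomic ergodic measures on $k^G$. Both have Rokhlin entropy $\log k$, and they have the same distribution of stabilizers. This contradicts Lemma \ref{lem:critical}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:free}]
Necessity follows from Lemma \ref{lem:critical}. If there is no exceptional measure, sufficiency is Theorem \ref{thm:main}. Otherwise the exceptional measure is carried by an invariant set $X_0$ which embeds in $k^G$. Then $X$ embeds in $(X \setminus X_0) \sqcup k^G$, which is isomorphic to $k^G$ by Theorem \ref{thm:sharp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shifts}]
Let $h_{\sup}(G)$ be the supremum of the finite Rokhlin entropies of free ergodic actions of $G$. Seward proved that $\rh(u_k^G) = \min(\log k, h_{\sup}(G))$ \cite[Theorem 1.10]{S2}. If this is less than $\log k$, then every ergodic measure on $\Free(n^G)$ has Rokhlin entropy at most $h_{\sup}(G) < \log k$. By Theorem \ref{thm:main}, $\Free(n^G)$ embeds in $\Free(k^G)$. Inclusion gives an embedding in the other direction, and the Schr\"oder--Bernstein construction gives an equivariant Borel isomorphism.

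Now suppose that $\rh(u_k^G) = \log k$. Two different $k$-element subsets of the alphabet give two ergodic measures on $\Free(n^G)$ of Rokhlin entropy $\log k$. By Corollary \ref{cor:free}, $\Free(n^G)$ does not embed in $k^G$.
\end{proof}

For sofic groups $\rh(u_k^G) = \log k$ (see \cite{S2}), so these free parts are pairwise non-isomorphic. In the other direction, the recent preprint \cite{OAI} constructs a group $G_0$ which is not surjunctive. Granting that result, \cite[Corollary 1.8 and Theorems 1.10--1.12]{S2} give $h_{\sup}(P \times G_0) = 0$ for every countable group $P$ with arbitrarily large finite subgroups. For $G = P \times G_0$, Corollary \ref{cor:shifts} then shows that the actions $\Free(k^G)$, $k \geq 2$, are all Borel isomorphic.

\end{document}
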